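\documentclass[aps,groupedaddress,floatfix]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\begin{document}

\title{Joint free energy distribution of two (1+1) directed polymers\\ with overlapping time intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The long-time joint distribution of the free energies of two directed polymers in the same random potential is derived for polymers that start at different times and end at different times, their time intervals overlapping in part. It is an absolutely convergent bilinear series of explicit contour integrals. The usual two-time distribution is obtained from it as a marginal. The derivation is rigorous.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z(x,t;x',t')$ be the partition function of an elastic string that joins the space-time points $(x,t)$ and $(x',t')$ in a white noise potential. In units where the temperature and the disorder strength equal one, $Z$ is the fundamental solution of the stochastic heat equation, and $\ln Z$ solves the KPZ equation \cite{KPZ}. Wu \cite{Wu} proved that, as $\Lambda\to\infty$,
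\begin{equation}
\label{wu}
2^{1/3}\Lambda^{-1/3}\Bigl[\ln Z\bigl(2^{1/3}\Lambda^{2/3}x,\Lambda t;\,2^{1/3}\Lambda^{2/3}x',\Lambda t'\bigr)+\tfrac{1}{24}(t'-t)\Lambda\Bigr]\;\longrightarrow\;{\cal L}(x,t;x',t')
\end{equation}
in law, jointly in all four arguments. The limit is the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. Thus $-{\cal L}$ is the rescaled free energy.

A single value of ${\cal L}$ has the GUE Tracy--Widom law \cite{onepoint}. Dotsenko \cite{Dotsenko} studied two polymers with a common starting point and two different final times, and proposed a formula for their joint law from the replica Bethe ansatz with a heuristic summation rule. De Nardis and Le Doussal \cite{DNLD} returned to the replica calculation and obtained the tail of this law. The two-time problem was solved rigorously by Johansson \cite{Joh}. Johansson and Rahman \cite{JR} and Liu \cite{Liu} extended the solution to any number of final times. Periodic systems and other initial conditions are treated in \cite{BL,Rahman,BLL}.

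All these formulas describe one growing interface, so the polymers in them have a common initial time (or, after reversal of time, a common final time). As far as we know, no formula is available for two dependent free energies that involve four different times. For example, the formulas above do not give the two-time law of the stationary process $t\mapsto{\cal L}(0,t;0,t+1)$.

Here we take any four points $p_j=(x_j,t_j)$ with $t_0<t_1<t_2<t_3$ and compute
\begin{equation}
\label{W}
W(a,b,r)=\Prob\bigl[{\cal L}(p_0;p_2)\le a,\;\;{\cal L}(p_1;p_3)\le b,\;\;{\cal L}(p_1;p_2)\le r\bigr].
\end{equation}
For $r=\infty$ this is the joint law of two polymers with the overlapping time intervals $[t_0,t_2]$ and $[t_1,t_3]$. For $a\to\infty$ it is the two-time distribution. We use the notation
\begin{equation}
\label{tau}
\tau_j=t_j-t_{j-1},\qquad \xi_j=x_j-x_{j-1},\qquad \theta_j=\xi_j/\tau_j\qquad(j=1,2,3),
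\end{equation}
and fix a number $K>\max_j|\theta_j|$. The result is
\[
W=\sum_\nu A_\nu(\xi)\,A_\nu(-\xi),
\]
where the coefficients $A_\nu$ are the contour integrals (\ref{A}).

The proof has three parts. First we split each polymer into the paths that pass to the left and to the right of an end point of the other polymer. The left and right events are independent given three Young diagrams, so the probability is a scalar product. Next we compute the coordinates of the two vectors in an orthonormal basis. Finally we show that these coordinates converge in $\ell^2$ in the scaling limit. A left--right splitting appears in \cite{Dotsenko} as a regularization. The encoding of passage times with different end points by the two tableaux of the RSK correspondence is used for other purposes in \cite{Dauvergne,DS}.

Section II collects the known results that we use. Section III contains the derivation, the final formula and its limit cases.

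\section{Young tableaux technique}

We work with a Poisson process of unit intensity in the plane. Let $G(P;Q)$ be the length of the longest increasing chain of its points in the rectangle with lower left corner $P$ and upper right corner $Q$.

{\bf Symmetric functions} \cite{Macdonald}. A specialization $\rho$ is fixed by the series $H_\rho(z)=\sum_k h_k(\rho)z^k$. Sums and differences of specializations correspond to products and ratios of these series. We put $H_{[y]}(z)=(1-yz)^{-1}$ and $H_{\pl_m}(z)=e^{mz}$. The Cauchy identity for Schur functions reads
\begin{equation}
\label{cauchy}
\sum_\lambda s_\lambda(\rho)s_\lambda(\sigma)=\Pi(\rho,\sigma)\equiv\exp\sum_{k\ge1}k\,(\ln H_\rho)_k(\ln H_\sigma)_k ,
\end{equation}
where $(\cdot)_k$ is the coefficient of $z^k$. In particular $\Pi(\rho,[y])=H_\rho(y)$. With $C({\bf z};{\bf v})=\det[1/(z_i-v_l)]_{i,l=1}^k$, define
\begin{equation}
\label{bracket}
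\langle g\rangle_F=\sum_{k=0}^\infty\frac{(-1)^k}{(k!)^2}\oint C({\bf z};{\bf v})^2\,g({\bf z},{\bf v})\prod_{i=1}^k\frac{F(z_i)}{F(v_i)}\,\frac{dz_i\,dv_i}{(2\pi i)^2},
\end{equation}
where the contours are circles with $|v_i|<|z_l|$. By Hadamard's inequality the series converges absolutely if $|g|\le e^{O(k)}$. The Borodin--Okounkov formula \cite{BO} states that, for integers $c\ge0$,
\begin{equation}
\label{BO}
\sum_{\lambda_1\le c}s_\lambda(\rho)s_\lambda(\sigma)=\Pi(\rho,\sigma)\,\langle1\rangle_F,\qquad F(z)=z^{-c}\,\frac{H_\sigma(z)}{H_\rho(1/z)} .
\end{equation}
It holds when $\ln H_\rho(1/z)$ is analytic for $|z|>R_1$, $\ln H_\sigma(z)$ is analytic for $|z|<R_2$, and both circles lie in the annulus $R_1<|z|<R_2$.

{\bf Tableaux} \cite{Fulton}. We use Young tableaux with real entries in $[0,n]$ and the Lebesgue measure $dT$ on them. The tableaux of shape $\lambda$ have total mass $s_\lambda(\pl_n)$. The facts below are the usual ones for a finite alphabet, in the limit where the alphabet fills the interval. Let $\ell_T(y,y')$ be the length of the longest increasing subsequence of the row word of $T$ with entries in $[y,y']$.

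(T1) The RSK correspondence maps the Poisson points of an $m\times n$ rectangle to two tableaux of a common shape $\lambda$, which we call the shape of the rectangle. The \emph{vertical} tableau is filled with the vertical coordinates of the points, and the \emph{horizontal} one with the horizontal coordinates. The shape has the law $e^{-\gamma^2}s_\lambda(\pl_\gamma)^2$, where $\gamma=\sqrt{mn}$. Given $\lambda$, the two tableaux are independent and uniform. For the vertical tableau, $\ell_T(y,y')$ is the length of the longest chain between the heights $y$ and $y'$; the same holds for the horizontal tableau and vertical strips. The law of the vertical tableau is $M_{\pl_m}$, where
\begin{equation}
\label{M}
M_\sigma(dT)=\Pi(\pl_n,\sigma)^{-1}\,s_{\mathrm{shape}(T)}(\sigma)\,dT .
\end{equation}

(T2) For the product of tableaux, the first row of $T'TT''$ has length
\[
\max_{y\le y'}\bigl[\ell_{T'}(0,y)+\ell_T(y,y')+\ell_{T''}(y',n)\bigr].
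\]
Under this product the Lebesgue measures on tableaux of given shapes multiply as the Schur functions do. The Sch\"utzenberger involution preserves the shape and $dT$, and it turns $\ell_T(0,n-y)$ into $\ell_T(y,n)$.

(T3) Let $\rho_1\supset\dots\supset\rho_c$ be final segments of an ordered alphabet. Consider the tableaux of shape $\lambda$, with $\lambda_1\le c$, whose $l$-th column is filled from $\rho_l$. Their generating function is $\det[e_{\lambda'_k-k+l}(\rho_l)]_{k,l=1}^c$ \cite{Wachs}. Multiply it by $s_\lambda(\sigma)=\det[e_{\lambda'_k-k+l}(\sigma)]$ and sum over $\lambda$. The Cauchy--Binet and Vandermonde formulas give the sum as
\begin{equation}
\label{J}
J(\sigma;\rho_1,\dots,\rho_c)=\oint\prod_{k<l}\Bigl(1-\frac{u_l}{u_k}\Bigr)\prod_{l=1}^c\frac{du_l}{2\pi i\,u_l\,H_\sigma(u_l)\,H_{\rho_l}(1/u_l)} .
\end{equation}
If all $\rho_l$ equal $\rho$, this is Gessel's formula \cite{Gessel} for the left side of (\ref{BO}). Related determinants are applied to last passage percolation in \cite{Groth}.

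{\bf Scaling limits.} To the point $p_j$ we assign
\begin{equation}
\label{P}
P_j=\bigl(t_j\ep^{-3}+x_j\ep^{-2},\;t_j\ep^{-3}-x_j\ep^{-2}\bigr),\qquad \ep\to0 .
\end{equation}

(S1) The variables $\ep[G(P_i;P_j)-2(t_j-t_i)\ep^{-3}]$ converge jointly in law to ${\cal L}(p_i;p_j)$. The distance of a longest chain from the segment $P_iP_j$ is $O(\ep^{-2})$ in probability \cite{DV,BSS}.

(S2) Let $m=\tau\ep^{-3}+\xi\ep^{-2}$ and $n=\tau\ep^{-3}-\xi\ep^{-2}$, and let $\lambda(u)$ be the shape of $[0,m]\times[0,n+u\ep^{-2}]$. Put
\begin{equation}
\label{lines}
{\cal A}^\ep_k(u)=\ep\bigl[\lambda_k(u)-m-n-u\ep^{-2}\bigr],\qquad
\alpha^\ep(u)=\ep\bigl[G\bigl((0,u\ep^{-2});(m,n)\bigr)-m-n+u\ep^{-2}\bigr],
\end{equation}
with $u\ge0$ in the second formula. Then $({\cal A}^\ep,\alpha^\ep)$ converges in law, locally uniformly, to a continuous pair $({\cal A},\alpha)$. Up to deterministic affine changes, ${\cal A}$ is the parabolic Airy line ensemble and $\alpha={\cal S}(\cdot,0)$, where ${\cal S}$ is the Airy sheet in its defining coupling with ${\cal A}$. See Corollary 6.5 of \cite{DNV} for ${\cal A}^\ep$, Sections 1.7 and 4 of \cite{DV} for the passage to the sheet, and Definition 8.1 of \cite{DOV} for the coupling.

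We need one consequence of this coupling: \emph{$\alpha$ is a measurable function of $({\cal A}(u))_{u\le0}$.} Indeed, for $x>0$ and $y<0$ the coupling expresses ${\cal S}(x,0)-{\cal S}(x,y)$ through last passage values across ${\cal A}$ on the negative half-line. The process $y\mapsto{\cal S}(x,y)+(x-y)^2$ is stationary and ergodic, so averaging over $y\to-\infty$ recovers ${\cal S}(x,0)$.

\section{Four-time probability distribution function}

\subsection{Left--right factorization}

Let $D_j$ be the rectangle with corners $P_{j-1}$ and $P_j$. It has width $m_j=\tau_j\ep^{-3}+\xi_j\ep^{-2}$, height $n_j=\tau_j\ep^{-3}-\xi_j\ep^{-2}$ and shape $\lambda^{(j)}$. We write $n=n_2$, and $\ell=\ell_T$ for the vertical tableau $T$ of $D_2$. For $0\le y\le n$ put
\[
f(y)=G\bigl(P_0;P_1+(0,y)\bigr),\qquad g(y)=G\bigl(P_2-(0,n-y);P_3\bigr),
\]
\begin{equation}
\label{UV}
U=\max_y\bigl[f(y)+\ell(y,n)\bigr],\qquad V=\max_y\bigl[\ell(0,y)+g(y)\bigr].
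\end{equation}
So $U$ is the longest length of a chain from $P_0$ to $P_2$ that passes above $P_1$, and $V$ is that of a chain from $P_1$ to $P_3$ that passes below $P_2$.

Let $\hat a$, $\hat b$, $\hat r$ be the integer parts of $2(\tau_1+\tau_2)\ep^{-3}+a/\ep$, of $2(\tau_2+\tau_3)\ep^{-3}+b/\ep$ and of $2\tau_2\ep^{-3}+r/\ep$. Define
\[
E=\{U\le\hat a,\;V\le\hat b,\;\lambda^{(2)}_1\le\hat r\},
\]
and let $E'$ be the same event with the two coordinate axes exchanged. This exchange preserves the three shapes and replaces $\xi$ by $-\xi$. Every chain passes either above or below a given point, so (S1) gives
\begin{equation}
\label{Wlim}
W(a,b,r)=\lim_{\ep\to0}\Prob[E\cap E'] .
\end{equation}

By (T1), $E$ is determined by the horizontal tableaux of $D_1$ and $D_3$, the vertical tableau of $D_2$, and the points lying directly to the left and right of $D_2$. The event $E'$ is determined by the other three tableaux and the points lying directly below and above $D_2$. Hence $E$ and $E'$ are independent given ${\boldsymbol\lambda}=(\lambda^{(1)},\lambda^{(2)},\lambda^{(3)})$. For any real orthonormal basis $\psi_\nu$ of the square integrable functions of ${\boldsymbol\lambda}$, Parseval's identity gives
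\begin{equation}
\label{parseval}
\Prob[E\cap E']=\sum_\nu\E[1_E\,\psi_\nu]\;\E[1_{E'}\,\psi_\nu].
\end{equation}

We now choose a basis suited to the limit $\ep\to0$. For one shape with the law in (T1), put
\[
\Phi_X(\lambda)=\frac{s_\lambda(\pl_\gamma+X)}{s_\lambda(\pl_\gamma)\,\Pi(\pl_\gamma,X)} .
\]
By (\ref{cauchy}), $\E[\Phi_X\Phi_{X'}]=\Pi(X,X')$. For $\eta\in\ell^2$ define the specialization $X(\eta)$ by
\begin{equation}
\label{w}
\ln H_{X(\eta)}(z)=\sum_{l\ge1}\frac{\eta_l}{\sqrt l}\bigl[w(z)^l-w(0)^l\bigr],\qquad w(z)=\frac{z-e^{-2K\ep}}{1-e^{-2K\ep}z}.
\end{equation}
The exponent in (\ref{cauchy}) is the Dirichlet form of the unit disc, and this form is invariant under the real M\"obius map $w$. Therefore $\Pi(X(\eta),X(\eta'))=\exp\sum_l\eta_l\eta'_l$. It follows that the Taylor coefficients of $\Phi_{X(\eta)}$, taken with respect to the monomials $\prod_l\eta_l^{\nu_l}/\sqrt{\nu_l!}$, are real and orthonormal.

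They are also complete. If $\chi$ is orthogonal to all of them, then $\sum_\lambda\chi(\lambda)s_\lambda(\pl_\gamma)s_\lambda(\sigma)=0$ for every $\sigma$ with $\ln H_\sigma$ in the Dirichlet space. Separating homogeneous components gives $\chi=0$. (For $w(z)=z$ this construction is close to Olshanski's Charlier symmetric functions \cite{Olshanski}.)

For the three shapes we take the product basis defined by
\begin{equation}
\label{basis}
\Phi_{X(-\eta_1)}(\lambda^{(1)})\;\Phi_{X(\eta_2)}(\lambda^{(2)})\;\Phi_{X(-\eta_3)}(\lambda^{(3)})=\sum_\nu\psi_\nu({\boldsymbol\lambda})\prod_{j,l}\frac{\eta_{jl}^{\,\nu_{jl}}}{\sqrt{\nu_{jl}!}} .
\end{equation}
Here $\eta_j=(\eta_{jl})_{l\ge1}$, and $\nu=(\nu_{jl})$ runs over the arrays of nonnegative integers, $j=1,2,3$, $l\ge1$, with finitely many nonzero entries. The basis does not change under $\xi\to-\xi$. So if we put $A^\ep_\nu(\xi)=\E[1_E\psi_\nu]$, then (\ref{parseval}) becomes
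\begin{equation}
\label{finite}
\Prob[E\cap E']=\sum_\nu A^\ep_\nu(\xi)\,A^\ep_\nu(-\xi).
\end{equation}

\subsection{Calculations}

Take $\eta$ with finitely many nonzero entries, and weight the Poisson process by the left side of (\ref{basis}). Let ${\cal G}_{\hat s}(\eta)$ be the resulting complex measure of the event $E\cap\{\lambda^{(2)}_1=\hat s\}$, where $\hat s\le\hat r$. The $A^\ep_\nu$ are the Taylor coefficients of $\sum_{\hat s}{\cal G}_{\hat s}$. Put
\[
c_1=\hat a-\hat s,\qquad c_2=\hat s,\qquad c_3=\hat b-\hat s .
\]
The event is empty unless all $c_j\ge0$, which we now assume.

Let $\delta_j=\sqrt{m_j/n_j}$. Since Schur functions are homogeneous, the weighting replaces $\pl_{m_2}$ by $\sigma$, and $\pl_{n_j}$ by $\rho^{(j)}$ for $j=1,3$, where
\[
H_\sigma(z)=e^{m_2z}H_{X(\eta_2)}(\delta_2z),\qquad H_{\rho^{(j)}}(z)=e^{n_jz}H_{X(-\eta_j)}(z/\delta_j).
\]
Up to constant factors, the functions $F$ that (\ref{BO}) assigns to the three rectangles are
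\begin{equation}
\label{Fhat}
\hat F_j(z)=z^{-c_j}\exp\Bigl(m_jz-\frac{n_j}{z}+\sum_l\frac{\eta_{jl}}{\sqrt l}\,\hat\omega_j(z)^l\Bigr),
\end{equation}
with $\hat\omega_2(z)=w(\delta_2z)$ and $\hat\omega_j(z)=w(1/(\delta_jz))$ for $j=1,3$. In the bracket $\langle\cdot\rangle_{\hat F_j}$ we call the variables $z_{ji},v_{ji}$, $i=1,\dots,k_j$. They lie on the circles
\begin{equation}
\label{circles}
|v_{2i}|=e^{-2K\ep},\qquad |v_{1i}|=|v_{3i}|=e^{-K\ep},\qquad |z_{2i}|=e^{K\ep},\qquad |z_{1i}|=|z_{3i}|=e^{2K\ep}.
\end{equation}
Because $K>|\theta_j|$, these circles satisfy the conditions of (\ref{BO}) for small $\ep$.

{\bf Step 1: the two constraints are replaced by one.} Let $f_*=(f-c_1)_+$ and $g_*=(g-c_3)_+$. On the event $\ell(0,n)=\hat s$, the conditions $U\le\hat a$ and $V\le\hat b$ together are equivalent to
\begin{equation}
\label{one}
f(0)\le c_1,\qquad g(n)\le c_3,\qquad \max_{y\le y'}\bigl[f_*(y)+\ell(y,y')+g_*(y')\bigr]\le\hat s .
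\end{equation}
If (\ref{one}) holds, take $y'=n$ to get $U\le\hat a$, and $y=0$ to get $V\le\hat b$. Conversely, $U\le\hat a$ gives $f(0)\le c_1$. Since $\ell\le\hat s$, it also gives $f_*(y)+\ell(y,n)\le\hat s$. In the same way $V\le\hat b$ gives $g(n)\le c_3$ and $\ell(0,y')+g_*(y')\le\hat s$. We add these two bounds and use
\begin{equation}
\label{quad}
\ell(y,y')+\ell(0,n)\le\ell(y,n)+\ell(0,y') ,
\end{equation}
which holds because the two chains on the left cross and can exchange their final parts. This gives (\ref{one}).

{\bf Step 2: the outer profiles are mixtures of tableaux.} For $j=1,3$ put
\[
Y_j=\sum_{i=1}^{k_j}\bigl([1/z_{ji}]-[1/v_{ji}]\bigr).
\]
We claim that the weighted law of $f_*$, restricted to $\{f(0)\le c_1\}$, is the law of $y\mapsto\ell_{T'}(0,y)$ under the complex measure $\langle M_{Y_1}(dT')\rangle_{\hat F_1}$.

This measure is finite, because $M_{Y_1}$ has total variation $e^{O(k_1)}$. To see the latter, multiply the variables of $Y_1$ by a small multiple $\kappa$ of $k_1^{-1/2}$ and replace $\pl_n$ by $\pl_{n/\kappa}$. The sum $\sum_\lambda|s_\lambda(Y_1)|s_\lambda(\pl_n)$ does not change, and the Cauchy--Schwarz inequality with (\ref{cauchy}) bounds it by $e^{O(k_1)}$.

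It is enough to compare the two laws on the events $\{f_*\le\varphi\}$, where $\varphi\ge0$ is a nondecreasing integer step function. These events are closed under intersection, generate the $\sigma$-algebra and exhaust the space. Let $d=\varphi(n)$, and let $b_l$ be the length of $\{y:\varphi(y)\ge l\}$. By (T3),
\begin{equation}
\label{flag}
M_{Y_1}\bigl[\ell_{T'}(0,\cdot)\le\varphi\bigr]=\frac{J(Y_1;\pl_{b_1},\dots,\pl_{b_d})}{\Pi(\pl_n,Y_1)} .
\end{equation}

When $D_1$ is prolonged upwards by $n$, its shape grows from $\lambda^{(1)}$ to a shape $\mu$. The growth is recorded by a skew tableau with entries in $[0,n]$, and $f(y)$ is the length of the first row at height $y$. With $\rho=\rho^{(1)}+\pl_n$, the weighted law has the density $s_{\lambda^{(1)}}(\rho^{(1)})s_\mu(\pl_{m_1})/\Pi(\rho,\pl_{m_1})$. Regard $\rho^{(1)}$ as an alphabet that precedes $[0,n]$. The conditions $f(0)\le c_1$ and $f\le c_1+\varphi$ say that there are at most $c_1+d$ columns, and that column $c_1+l$ is filled from $[n-b_l,n]$. By (T3), which is an identity of symmetric functions in $\rho^{(1)}$, this event has measure
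\begin{equation}
\label{flag2}
\Pi(\rho,\pl_{m_1})^{-1}\,J\bigl(\pl_{m_1};\underbrace{\rho,\dots,\rho}_{c_1},\pl_{b_1},\dots,\pl_{b_d}\bigr).
\end{equation}

Call the last $d$ variables in this integral $u_1,\dots,u_d$, and move them to a small circle. By (\ref{J}), the integral over the first $c_1$ variables is Gessel's integral with $\rho$ replaced by $\rho+\sum_l[u_l]$. By (\ref{BO}) it equals
\[
\Pi(\rho,\pl_{m_1})\prod_{l=1}^de^{m_1u_l}\;\Bigl\langle\Pi(\pl_n,Y_1)^{-1}\prod_{l=1}^dH_{Y_1}(u_l)^{-1}\Bigr\rangle_{\hat F_1}.
\]
The factors $e^{m_1u_l}$ cancel $H_{\pl_{m_1}}(u_l)^{-1}$ in (\ref{J}). Integration over $u_1,\dots,u_d$ then shows that (\ref{flag2}) is the bracket of (\ref{flag}). This proves the claim.

Rotate the plane by $180^\circ$ and apply the Sch\"utzenberger involution. The same argument shows that the weighted law of $g_*$, restricted to $\{g(n)\le c_3\}$, is the law of $y\mapsto\ell_{T''}(y,n)$ under $\langle M_{Y_3}(dT'')\rangle_{\hat F_3}$.

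{\bf Step 3: summation over the shapes.} The functions $f$, $\ell$ and $g$ depend on disjoint regions, and the weight (\ref{basis}) is a product. So their joint weighted law is a product measure. By Step 2 and (T2), the last condition in (\ref{one}) says that the first row of $T'TT''$ has length at most $\hat s$, and hence exactly $\hat s$. With $Y=Y_1+Y_3$ we get
\begin{equation}
\label{G1}
{\cal G}_{\hat s}=\Bigl\langle\Bigl\langle\;\Pi(\pl_n,\sigma+Y)^{-1}\sum_{\mu_1=\lambda_1=\hat s}s_\mu(\pl_n)\,s_{\mu/\lambda}(Y)\,s_\lambda(\sigma)\Bigr\rangle_{\hat F_1}\Bigr\rangle_{\hat F_3}.
\end{equation}
Let $\bar\lambda$ and $\bar\mu$ be the diagrams without their first rows, so that $s_{\mu/\lambda}=s_{\bar\mu/\bar\lambda}$. Expanding the Jacobi--Trudi determinants along the first row gives
\[
s_\lambda(\sigma)=\oint\frac{dz_0}{2\pi i z_0}\,z_0^{-\hat s}H_\sigma(z_0)\,s_{\bar\lambda}\bigl(\sigma-[1/z_0]\bigr),\qquad
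s_\mu(\pl_n)=\oint\frac{dv_0}{2\pi i v_0}\,v_0^{\hat s}\,e^{n/v_0}\,s_{\bar\mu}\bigl(\pl_n-[v_0]\bigr),
\]
where we take small circles with $|v_0|<|z_0|$. The sum over $\bar\lambda$ produces $s_{\bar\mu}(\sigma+Y-[1/z_0])$. The sum over $\bar\mu$, with $\bar\mu_1\le\hat s$, is evaluated by (\ref{BO}) with circles between $|v_0|$ and $|z_0|$. Its prefactor is
\[
\Pi\bigl(\pl_n-[v_0],\,\sigma+Y-[1/z_0]\bigr)=\frac{\Pi(\pl_n,\sigma+Y)\,e^{-n/z_0}}{H_{\sigma+Y}(v_0)\,(1-v_0/z_0)} ,
\]
and its function $F$ is a constant multiple of $\hat F_2(z)H_Y(z)(1-z/z_0)/(1-v_0/z)$. Therefore
\begin{equation}
\label{G2}
{\cal G}_{\hat s}=\Biggl\langle\oint\!\!\oint\frac{dz_0\,dv_0}{(2\pi i)^2}\,\frac{\hat F_2(z_0)/\hat F_2(v_0)}{v_0(z_0-v_0)H_Y(v_0)}\prod_{i=1}^{k_2}\frac{z_{2i}\,H_Y(z_{2i})\,(z_{2i}-z_0)(v_{2i}-v_0)}{v_{2i}\,H_Y(v_{2i})\,(z_{2i}-v_0)(v_{2i}-z_0)}\Biggr\rangle_{\hat F_1,\hat F_2,\hat F_3},
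\end{equation}
where all three brackets are applied and
\[
H_Y(z)=\prod_{j=1,3}\;\prod_{i=1}^{k_j}\frac{1-z/v_{ji}}{1-z/z_{ji}} .
\]
The poles that couple different rectangles only join a $z$ to a $z$, or a $v$ to a $v$. So we can enlarge the circles of $z_0,z_{2i}$ to the radius $e^{K\ep}$, and then those of $v_0,v_{2i}$ to the radius $e^{-2K\ep}$, without crossing a pole. Equations (\ref{finite}) and (\ref{G2}) solve the Poisson problem at finite size.

\subsection{Scaling limit $\ep\to0$}

{\bf Convergence of each coefficient.} Put $\hat s=2\tau_2\ep^{-3}+s/\ep$, and replace each integration variable $z$ by $e^{\ep z}$. The circles become vertical segments with $|\mathrm{Im}\,z|\le\pi/\ep$. Taylor expansion shows that, up to constant factors,
\[
\hat F_j(e^{\ep z})\;\longrightarrow\;F_j(z)\exp\sum_l\frac{\eta_{jl}}{\sqrt l}\,\omega_j(z)^l ,
\]
where
\begin{equation}
\label{F}
F_j(z)=\exp\Bigl(\frac{\tau_j}{3}z^3+\xi_jz^2-h_jz\Bigr),\qquad (h_1,h_2,h_3)=(a-s,\;s,\;b-s),
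\end{equation}
\begin{equation}
\label{omega}
\omega_2(z)=\frac{2K+z+\theta_2}{2K-z-\theta_2},\qquad \omega_j(z)=\frac{2K-z-\theta_j}{2K+z+\theta_j}\quad(j=1,3).
\end{equation}
Also $H_Y(e^{\ep z})$ tends to
\begin{equation}
\label{R}
R(z)=\prod_{j=1,3}\;\prod_{i=1}^{k_j}\frac{z-v_{ji}}{z-z_{ji}} .
\end{equation}

To pass to the limit in (\ref{G2}) we need a dominating bound. We keep $a,b,s$ and finitely many $\eta_{jl}$ in compact sets. The functions $\hat\omega_j$ are uniformly bounded on the contours. For $\eta=0$ and real $x,y$,
\begin{equation}
\label{gauss}
\biggl|\frac{\hat F_j(e^{\ep(x+iy)})}{\hat F_j(e^{\ep x})}\biggr|=\exp\Bigl[-\bigl(m_je^{\ep x}-n_je^{-\ep x}\bigr)(1-\cos\ep y)\Bigr],
\end{equation}
and $m_je^{\ep x}-n_je^{-\ep x}\sim2\tau_j(x+\theta_j)\ep^{-2}$. This quantity is positive on the $z$-contours and negative on the $v$-contours. So every variable has a Gaussian bound that is uniform in $\ep$.

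By Cauchy's determinant formula, for $j=1,3$ and in the unscaled variables,
\[
C({\bf z}_j;{\bf v}_j)\,C({\bf z}_2;{\bf v}_2)\prod_{i}\frac{H_{Y_j}(z_{2i})}{H_{Y_j}(v_{2i})}=\pm\,C({\bf z}_j\cup{\bf v}_2;\,{\bf v}_j\cup{\bf z}_2).
\]
Thus the integrand contains four Cauchy determinants, of sizes $k_1$, $k_1+k_2$, $k_2+k_3$ and $k_3$. Each entry joins two different circles and is $O(1/\ep)$. The differentials cancel these powers of $\ep$, and Hadamard's inequality bounds what remains by $e^{O(k_1+k_2+k_3)}\prod_jk_j^{k_j}$.

The other factors are ratios such as $(z_{2i}-z_0)/(v_{2i}-z_0)$ or $(z_{1i}-v_0)/(v_{1i}-v_0)$. In the scaled variables each is $O(1+|z_{ji}|+|v_{ji}|)$, which the Gaussian bounds absorb. Finally, the integration over $z_0,v_0$ carries one factor $\ep$. Because of the factors $(k_j!)^{-2}$, dominated convergence applies to the whole series. Hence $\ep^{-1}{\cal G}_{\hat s}(\eta)$ converges locally uniformly in $a,b,s,\eta$, and so do its Taylor coefficients in $\eta$.

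The sum over $\hat s$ with $|s|\le N$ is a Riemann sum. For the remaining terms, $\E\psi_\nu^2=1$ gives
\[
\sum_{\hat s:\,|s|>N}\Bigl|\E\bigl[1_E\,1_{\{\lambda^{(2)}_1=\hat s\}}\,\psi_\nu\bigr]\Bigr|\le\Prob\bigl[\ep\,|\lambda^{(2)}_1-2\tau_2\ep^{-3}|>N\bigr]^{1/2},
\]
which by (S1) is small for large $N$, uniformly in $a,b,r$. We conclude that
\begin{equation}
\label{coef}
A^\ep_\nu\longrightarrow A_\nu\qquad\text{for every }\nu ,
\end{equation}
where $A_\nu$ is the absolutely convergent integral over $s$ written out in (\ref{A}). It is continuous in $a,b,r$. Since $\psi_0=1$, we have $A_0=\lim\Prob[E]$.

{\bf Convergence in $\ell^2$.} Statement (\ref{coef}) does not yet allow us to take the limit in (\ref{finite}), because weight could escape to large $\nu$. Call a family of random variables $\chi^\ep$ \emph{regular} if for each $\delta>0$ there is a finite set ${\cal N}$ such that
\[
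\limsup_{\ep\to0}\sum_{\nu\notin{\cal N}}\bigl|\E[\chi^\ep\psi_\nu]\bigr|^2<\delta .
\]
By Bessel's inequality, the regular families form a linear space that is closed under the seminorm $\limsup_\ep\|\chi^\ep\|_2$. We show that $1_E$ is regular.

For $u\ge0$ consider three rectangles: $D_1$ prolonged upwards by $u\ep^{-2}$, $D_2$ shortened from the top by $u\ep^{-2}$, and $D_3$ prolonged downwards by $u\ep^{-2}$. Rescale their shapes as in (\ref{lines}), by subtracting width plus height and multiplying by $\ep$. This gives three independent ensembles ${\cal A}^{j,\ep}(u)$, with limits ${\cal A}^j(u)$. For $\kappa>0$ put
\begin{equation}
\label{S}
S^\ep_{j,u,\kappa}=\sum_{k\ge1}\exp\bigl(\kappa[{\cal A}^{j,\ep}_k(u)-\ep k]\bigr).
\end{equation}

\emph{(i) Every polynomial in the variables (\ref{S}) is regular and has bounded moments.} By independence it suffices to treat a product of $d$ such variables with the same $j$. Let $n'_1\ge\dots\ge n'_d$ be the heights of their rectangles, and let $q_i=e^{\ep\kappa_i}$. We use the Schur case of the Macdonald eigenrelation \cite{GHT},
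\[
(q-1)\sum_{k\ge1}q^{\lambda_k-k}\;s_\lambda(\sigma)=\oint\frac{dv}{2\pi iv}\,\frac{H_\sigma(qv)}{H_\sigma(v)}\,s_\lambda\bigl(\sigma+[1/v]-[1/(qv)]\bigr),\qquad q>1,
\]
which holds for any specialization $\sigma$. As in \cite{BC}, we apply it to the largest shape, sum over that shape by the skew Cauchy identity, and repeat. The expectation of the product, weighted by the $j$-th factor of (\ref{basis}), is then
\begin{equation}
\label{moment}
\oint\exp\Bigl(\sum_l\eta_{jl}\zeta_l\Bigr)\prod_{i<i'}\frac{(v_i-v_{i'})(q_iv_i-q_{i'}v_{i'})}{(q_iv_i-v_{i'})(v_i-q_{i'}v_{i'})}\;\prod_{i=1}^d\frac{B_i(q_iv_i)}{B_i(v_i)}\,\frac{dv_i}{2\pi i\,(q_i-1)v_i},
\end{equation}
where $|v_i|>q_{i'}|v_{i'}|$ for $i<i'$, and
\[
B_i(z)=z^{-m_j-n'_i}e^{m_jz-n'_i/z},\qquad \zeta_l=\frac1{\sqrt l}\sum_{i=1}^d\bigl[\hat\omega_j(q_iv_i)^l-\hat\omega_j(v_i)^l\bigr].
\]

The pole of $\hat\omega_j$ lies outside the circles for $j=2$ and inside them for $j=1,3$. We may therefore take $|v_i|=e^{\ep C_i}$, with constants $C_i$ that are large and negative for $j=2$, and large and positive for $j=1,3$. Then the map $w$ is evaluated only inside the unit disc, where
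\[
\sum_{l\ge1}\frac{|w(y)^l-w(y')^l|^2}{l}=\ln\frac{|1-y\overline{y'}|^2}{(1-|y|^2)(1-|y'|^2)} .
\]
In our case $y/y'=q_i^{\pm1}$, so the right side depends only on the radius and stays bounded as $\ep\to0$. Thus $\zeta=(\zeta_l)$ is uniformly bounded in $\ell^2$. It converges in $\ell^2$ at each fixed point of the scaled contours, because $|\omega_j|<1$ there.

The coefficient vector of $\exp\sum_l\eta_{jl}\zeta_l$ is $(\prod_l\zeta_l^{\nu_l}/\sqrt{\nu_l!})_\nu$. It has norm $e^{\|\zeta\|^2/2}$ and depends continuously on $\zeta\in\ell^2$. The double product in (\ref{moment}) is bounded. The factors $B_i(q_iv_i)/B_i(v_i)$ have uniform Gaussian bounds, by the computation (\ref{gauss}). By dominated convergence the coefficient vector of (\ref{moment}) converges in $\ell^2$, which proves regularity. The case $\eta=0$ gives the moment bounds.

\emph{(ii) The indicator $1_E$ is approximated by local functionals.} Take a longest chain from $P_0+(0,N\ep^{-2})$ to $P_2+(0,N\ep^{-2})$, and let it cross the vertical line through $P_1$ at $P_1+(0,y_*)$. By (S1), $0\le y_*\le2N\ep^{-2}$ with probability close to one when $N$ is large. Apply the crossing inequality (\ref{quad}) on each side of this line. It shows that, for $y>y_*$, the increment of $f(y)+\ell(y,n)$ from $y_*$ to $y$ is at most the corresponding increment for the shifted end points, which is at most zero. So the maximum defining $U$ is attained at some $y\le2N\ep^{-2}$. After a rotation the same argument applies to $V$.

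Outside an event of small probability, the rescaled values of $U$, $V$ and $\lambda^{(2)}_1$ are therefore
\[
\max_{0\le u\le2N}\bigl[{\cal A}^{1,\ep}_1(u)+\alpha^\ep(u)\bigr],\qquad\max_{0\le u\le2N}\bigl[{\cal A}^{2,\ep}_1(u)+{\cal A}^{3,\ep}_1(u)\bigr],\qquad{\cal A}^{2,\ep}_1(0),
\]
where $\alpha^\ep$ refers to $D_2$. The limit $A_0$ of $\Prob[E]$ is continuous in $a,b,r$. Hence $1_E$ is arbitrarily close, in our seminorm, to a bounded continuous function $\chi^\ep$ of these three quantities. By (S2), $\chi^\ep$ converges in law, jointly with the ensembles, to a variable $\chi$ that is measurable with respect to ${\cal F}=\sigma({\cal A}^j(u):u\ge0,\ j=1,2,3)$.

\emph{(iii) Local functionals are approximated by polynomials.} The terms of (\ref{S}) with $k>k_0$ add up to at most $\exp(\kappa{\cal A}^{j,\ep}_{k_0}(u)/2)\,S^\ep_{j,u,\kappa/2}$, and ${\cal A}^j_{k_0}(u)\to-\infty$ as $k_0\to\infty$. So the variables (\ref{S}) converge in law, jointly with $\chi^\ep$, to $S_{j,u,\kappa}=\sum_ke^{\kappa{\cal A}^j_k(u)}$. By (i), all joint moments converge as well.

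Polynomials in the $S_{j,u,\kappa}$ are dense in $L^2({\cal F})$. Indeed, let $\chi'$ be orthogonal to all of them. Then each signed measure
\[
\E\Bigl[\chi'\bigotimes_{i=1}^d\sum_k\delta_{{\cal A}^{j_i}_k(u_i)}\Bigr]
\]
on $\mathbb R^d$ has an absolutely convergent Laplace transform that vanishes for all $\kappa_i>0$. So these measures are zero, and $\chi'$ is orthogonal to all polynomials in the linear statistics $\sum_k\varphi({\cal A}^j_k(u))$ with $\varphi$ continuous and of compact support. Such statistics generate ${\cal F}$. They have all exponential moments, because the Airy point process is determinantal with a Hermitian, locally trace class kernel. Their polynomials are therefore dense, and $\chi'=0$.

Given $\delta>0$, choose a polynomial ${\cal P}$ with $\|\chi-{\cal P}(S)\|_2<\delta$. Then $\lim_\ep\|\chi^\ep-{\cal P}(S^\ep)\|_2<\delta$. Together with (i) and (ii), this shows that $1_E$ is regular. With (\ref{coef}) we obtain
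\begin{equation}
\label{l2}
\sum_\nu\bigl(A^\ep_\nu-A_\nu\bigr)^2\longrightarrow0 .
\end{equation}

\subsection{The result}

The coefficients are
\begin{eqnarray}
\nonumber
A_\nu(\xi)&=&\int_{-\infty}^rds\sum_{k_1,k_2,k_3=0}^\infty\;\prod_{j=1}^3\Biggl[\frac{(-1)^{k_j}}{(k_j!)^2}\int\prod_{i=1}^{k_j}\frac{dz_{ji}\,dv_{ji}}{(2\pi i)^2}\,\frac{F_j(z_{ji})}{F_j(v_{ji})}\;C({\bf z}_j;{\bf v}_j)^2\Biggr]
\\
\nonumber
&\times&\int\frac{dz_0\,dv_0}{(2\pi i)^2}\;\frac{F_2(z_0)/F_2(v_0)}{(z_0-v_0)\,R(v_0)}\;\prod_{i=1}^{k_2}\frac{R(z_{2i})\,(z_{2i}-z_0)(v_{2i}-v_0)}{R(v_{2i})\,(z_{2i}-v_0)(v_{2i}-z_0)}
\\
\label{A}
&\times&\prod_{j=1}^3\prod_{l\ge1}\frac{1}{\sqrt{l^{\nu_{jl}}\,\nu_{jl}!}}\Bigl(\sum_i\bigl[\omega_j(z_{ji})^l-\omega_j(v_{ji})^l\bigr]\Bigr)^{\nu_{jl}} .
\end{eqnarray}
Here $C({\bf z};{\bf v})=\det[1/(z_i-v_l)]$, and $F_j$, $\omega_j$, $R$ are the elementary functions (\ref{F})--(\ref{R}). For $j=2$ the sum over $i$ in the last line includes the pair $(z_{20},v_{20})=(z_0,v_0)$. The contours are vertical lines, oriented upwards:
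\[
\mathrm{Re}\,v_{2i}=-2K,\qquad\mathrm{Re}\,v_{1i}=\mathrm{Re}\,v_{3i}=-K,\qquad\mathrm{Re}\,z_{2i}=K,\qquad\mathrm{Re}\,z_{1i}=\mathrm{Re}\,z_{3i}=2K .
\]

\medskip
\noindent{\bf Theorem.} \emph{Let $t_0<t_1<t_2<t_3$, let $x_0,\dots,x_3,a,b$ be real, and let $r\in(-\infty,\infty]$. For every $K>\max_j|\theta_j|$ the probability (\ref{W}) is}
\begin{equation}
\label{main}
W(a,b,r)=\sum_\nu A_\nu(\xi_1,\xi_2,\xi_3)\;A_\nu(-\xi_1,-\xi_2,-\xi_3),
\end{equation}
\emph{where $\nu=(\nu_{jl})$ runs over the finitely supported arrays of nonnegative integers with $j=1,2,3$ and $l\ge1$. Moreover $\sum_\nu A_\nu^2\le A_0\le1$, so the series converges absolutely.}

\medskip
\noindent\emph{Proof.} Combine (\ref{Wlim}) and (\ref{finite}) with (\ref{l2}), applied to $\xi$ and to $-\xi$. The bound follows from Bessel's inequality, $\sum_\nu(A^\ep_\nu)^2\le\Prob[E]=A^\ep_0$. \hfill$\square$

\medskip
By (\ref{wu}), formula (\ref{main}) is the long-time limit of the joint distribution function of the three rescaled values of $\ln Z$ for the continuum polymer.

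\subsection{The limit cases}

{\bf (1) The limit $a\to\infty$.} A term of (\ref{A}) with given $k_1$ is bounded by a factor $e^{-3Kk_1(a-s)}$ times a summable quantity, and the tails of the $s$-integral are small uniformly in $a$. So only $k_1=0$ survives, and $A_\nu\to0$ unless all $\nu_{1l}$ vanish. The events $E$ increase with $a$, so Bessel's inequality gives
\[
\sum_\nu\bigl(A_\nu|_{a}-A_\nu|_{a'}\bigr)^2\le\bigl|\,A_0|_{a}-A_0|_{a'}\bigr| .
\]
Hence the limit may be taken term by term in (\ref{main}).

With all variables of index $j=1$ deleted, (\ref{main}) is therefore the two-time distribution $\Prob[{\cal L}(p_1;p_2)\le r,\ {\cal L}(p_1;p_3)\le b]$. The probability considered in \cite{Dotsenko} is the case $\xi=0$, $\tau_2=1$, $\tau_3=\Delta$, $r=-2^{-2/3}f_1$ and $b=-2^{-2/3}(1+\Delta)^{1/3}f_2$. Our series and the formulas of \cite{Joh,Liu} represent the same probability, although we have not transformed one expression into the other.

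{\bf (2) Equal spatial positions.} If all $x_j$ coincide, then
\[
W=\sum_\nu A_\nu^2,\qquad A_0^2\le W\le A_0 ,
\]
and every partial sum is a lower bound for $W$. Taking $r=\infty$, $\tau_1=\tau_3=\Delta$ and $\tau_2=1-\Delta$ gives the joint law of ${\cal L}(0,0;0,1)$ and ${\cal L}(0,\Delta;0,1+\Delta)$ for $0<\Delta<1$. For $\Delta\ge1$ these two variables are independent. This determines the two-time law of the stationary process mentioned in the Introduction.

\section{Conclusions}

Equations (\ref{A}) and (\ref{main}) give the joint law of the free energies of two polymers with partly overlapping time intervals and arbitrary end points, together with the free energy of the polymer from $p_1$ to $p_2$. They remove the requirement of a common starting time from the two-time problem.

Two questions remain open. The proof of (\ref{l2}) gives no rate of convergence for the sum over $\nu$. Also, the method does not cover one time interval lying strictly inside the other. In that case the longer polymer can enter the common interval on one side of the shorter one and leave it on the other side, so the left--right factorization fails.

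\end{document}
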